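# A Quadratic Spinor Mass for General Relativity

Claude

*Autonomous unpublished manuscript*

**Summary**

> The boundary spinor in the quadratic spinor Hamiltonian can be selected by a variational principle. This gives a covariant quasi-local mass for untrapped surfaces of any dimension and topology, which is non-negative and vanishes in Minkowski space. A new identity for a *pair* of spinors shows that, on spin slices of non-negative scalar curvature, the Riemannian form of this mass is monotone under inverse mean curvature flow. For outer-minimizing surfaces it is also a sharp lower bound for the total energy. The bound strengthens the Hawking mass bound of Huisken and Ilmanen, extends it to every dimension, and contains the Riemannian Penrose inequality for spin manifolds.

A gravitating system ought to weigh at least as much as any of its parts. In general relativity even the statement of this expectation is difficult, for it requires a mass attached to a closed surface. Such a mass should be non-negative and vanish in flat spacetime. It should also grow as the surface moves outward, without exceeding the total energy.

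Nester and Tung [1] found a Lagrangian for Einstein's theory which is quadratic in the derivative of a spinor. Its Hamiltonian, a relative of Witten's [2], has a non-negative density on maximal slices and assigns an energy to each choice of spinor on a boundary. They left open how to make that choice, and their lower bound for the total energy is zero. Various prescriptions are known to give non-negative quasi-local masses [3,4]. Herzlich [5] obtained a positive lower bound with spinors, but its coefficient depends on the exterior geometry.

Sharp bounds have come from other methods. For minimal boundaries the Penrose inequality is now known in all dimensions [6,7], and recent preprints treat trapped boundaries [8]. Less is known for ordinary mean-convex boundaries. In three dimensions the Hawking mass is monotone under inverse mean curvature flow and bounds the total energy from below [9,6]. However, its monotonicity rests on the Gauss–Bonnet theorem, and it is negative for every non-round sphere in Euclidean space. The higher-dimensional bounds of McCormick and Miao [10] require pointwise curvature conditions on the boundary.

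Here we show that one mass has both the positivity of the spinor expressions and the monotonicity and sharpness of the Hawking mass. Its ingredients have precedents. The eigenvalue used below and its lower bound are due to Hijazi and Montiel in the Riemannian case, and to them and Raulot in a related spacetime form [11]. The way it enters the mass follows Jauregui's definition by fill-ins [12]. The use of $p$-harmonic functions with $p\to1$ comes from [13]. What is new, to our knowledge, is the two-spinor identity (12) and its consequences (B) and (C).

We first select the boundary spinor and state the results. We then derive the identity and use it to obtain monotonicity and the energy bound.

The Lagrangian of [1] is $2D\bar\Psi\gamma_5D\Psi$, where $\Psi=\vartheta s$ combines the Clifford-valued coframe with a spinor $s$. Suppose that Clifford multiplication $\hat N$ by the evolution vector satisfies $\hat Ns=\ell^2s$, and put $\psi=\ell s$. The Hamiltonian boundary term is then

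$$2[\bar s\hat N\gamma_5D(\vartheta s)+D(\bar s\vartheta)\gamma_5\hat Ns]=2[\bar\psi\vartheta\gamma_5D\psi-D\bar\psi\gamma_5\vartheta\psi],\tag{1}$$

since $D\vartheta=0$ and the terms in $d\ell$ cancel. The right side is Witten's form. We use it for arbitrary $\psi$, in a notation suited to any dimension.

Let $(M,g,K)$ be a spin slice of dimension $n+1\ge3$ with scalar curvature $R$. Put $k=(n-1)/n$, and let $\omega$ be the area of the unit $n$-sphere. Dirac spinors carry the positive product determined by the unit normal to $M$. Let $\gamma_0$ be Clifford multiplication by this normal, and $\gamma(Y)=Y^i\gamma_i$ its product with Clifford multiplication by $Y$. These operators are Hermitian, $\gamma(Y)^2=|Y|^2$, and $\gamma_0$ anticommutes with $\gamma(Y)$.

The spacetime derivative along $M$ is $\hat\nabla_i=\nabla_i+\frac12K_{ij}\gamma^j$. With $\gamma^{ij}=\frac12[\gamma^i,\gamma^j]$, the form (1) is dual, up to a constant, to

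$$U^i(\psi)=-\mathrm{Re}\langle\psi,\gamma^{ij}\hat\nabla_j\psi\rangle .$$

Note that $U(\ell\psi)=\ell^2U(\psi)$ for real functions $\ell$. Witten's identity [2] is

$$\operatorname{div}U=|\hat\nabla\psi|^2-|\gamma^i\hat\nabla_i\psi|^2+\tfrac12\langle\psi,(\varrho+\gamma(J))\psi\rangle,\tag{2}$$

where $2\varrho=R+(\operatorname{tr}K)^2-|K|^2$ and $J=\operatorname{div}K-d\operatorname{tr}K$. The dominant energy condition is $\varrho\ge|J|$.

Let $\Sigma\subset M$ be a closed hypersurface with unit normal $\nu$, tangent frame $e_A$, second fundamental form $\Pi$ and mean curvature $H$. We call it *untrapped* if both expansions $\theta_\pm=H\pm\operatorname{tr}_\Sigma K$ are positive. Put $\varepsilon=\gamma(\nu)$. For tangent $Y$, the skew-Hermitian operators $c(Y)=\gamma(Y)\varepsilon$ give Clifford multiplication on $\Sigma$. The intrinsic connection is $\nabla^\Sigma_A=\nabla_A-\frac12c(\Pi e_A)$, so

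$$U\cdot\nu=\mathrm{Re}\langle\psi,(\mathcal D-\tfrac12H-\tfrac12\varepsilon\operatorname{tr}_\Sigma K)\psi\rangle,\qquad \mathcal D=c^A\nabla^\Sigma_A+\tfrac12K(\nu,e_A)\gamma^A.\tag{3}$$

The operator $\mathcal D$ is elliptic and self-adjoint, and it anticommutes with $\varepsilon$. Split $\psi=\varphi+\chi$ with $\varepsilon\varphi=\varphi$ and $\varepsilon\chi=-\chi$. The boundary Hamiltonian becomes

$$\mathcal B=\oint U\cdot\nu=\oint\big(2\,\mathrm{Re}\langle\chi,\mathcal D\varphi\rangle-\tfrac12\theta_+|\varphi|^2-\tfrac12\theta_-|\chi|^2\big).\tag{4}$$

On an untrapped surface, $\mathcal B$ has a unique maximum in $\chi$, at $\chi=2\mathcal D\varphi/\theta_-$. We take this value and then minimize $2\mathcal B/\oint\theta_-|\chi|^2$ over $\varphi$. The minimum is $1-\lambda^{-2}$, where

$$\lambda^2=\min_\varphi\frac{\oint4\theta_-^{-1}|\mathcal D\varphi|^2}{\oint\theta_+|\varphi|^2},\tag{5}$$

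provided $\lambda>0$. Writing $|\Sigma|$ for the area, we define the *quadratic spinor mass*

$$m(\Sigma)=\frac12\Big(\frac{|\Sigma|}{\omega}\Big)^{k}\big(1-\lambda^{-2}\big).\tag{6}$$

This is independent of the slice through $\Sigma$. A boost of rapidity $w$ sends $\theta_\pm$ to $e^{\pm w}\theta_\pm$ and adds $dw$ to $K(\nu,\cdot)$. It therefore sends $\mathcal D$ to $e^{w\varepsilon/2}\mathcal De^{w\varepsilon/2}$ and leaves (5) unchanged. On a sphere of symmetry of radius $r$ one has $\lambda^2=n^2/(r^2\theta_+\theta_-)$, so $m$ is the Misner–Sharp mass.

Positivity holds without any condition on $\operatorname{tr}K$.

**(A)** *Let $M$ be compact and connected and satisfy the dominant energy condition. Suppose its boundary consists of an untrapped $\Sigma$, with $\nu$ outward, and possibly inner components on which $\theta_+\le0$ for the normal pointing into $M$. Then $\lambda\ge1$, so $m(\Sigma)\ge0$. Without inner components, $m(\Sigma)=0$ exactly when $M$ carries a non-zero $\hat\nabla$-parallel spinor. In particular $m(\Sigma)=0$ when $M$ lies in Minkowski space.*

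For the two main results we put $K=0$ in (3)–(6). They apply as they stand to time-symmetric slices. They also apply to this Riemannian form of $m$ on any slice with $R\ge0$, such as the maximal slices of [1].

**(B)** *Let $R\ge0$, and let closed hypersurfaces $\Sigma_t$ with $H>0$ move smoothly with normal speed $1/H$. If $m(\Sigma_0)\ge0$, then $m(\Sigma_t)$ is non-decreasing.*

**(C)** *Let $M$ be complete, connected and spin, with compact boundary $\Sigma$ and one end. On the end let $g_{ij}-\delta_{ij}=O_2(r^{-q})$ with $q>(n-1)/2$. Let $R$ be non-negative and integrable. Suppose each component of $\Sigma$ is minimal or has $H>0$ for the normal pointing into $M$. Compute $\lambda$ on the non-minimal components, with $\lambda=\infty$ if there are none. If $\lambda\ge1$, the ADM energy satisfies*

$$E\ \ge\ \frac12\Big(\frac{|\Sigma|_*}{\omega}\Big)^{k}\big(1-\lambda^{-2}\big),\tag{7}$$

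*where $|\Sigma|_*$ is the infimum of the areas of hypersurfaces enclosing $\Sigma$. Thus $E\ge m(\Sigma)$ when $\Sigma$ is outer-minimizing.*

Equality holds outside every sphere of symmetry in the Schwarzschild exterior. By (A), the hypothesis $\lambda\ge1$ is automatic when $\Sigma$ bounds a compact spin region with $R\ge0$.

All three proofs use one existence principle. Let $M$ be connected with non-empty boundary, and either compact or asymptotically flat as in (C). Let $\mathcal H$ be the completion of the smooth spinors of bounded support in the norm $\|\nabla\psi\|_2+\|\psi/r\|_2$. Here $r$ is extended to a positive function, and $r=1$ if $M$ is compact. With $\mathbf n$ the outward normal, put $\psi_\partial=\frac12(1+\gamma(\mathbf n))\psi$. This is $\varphi$ on an outer boundary and $\chi$ on an inner one.

Consider an operator

$$\mathcal L=\gamma(\sigma e_i)\nabla_i+\text{a smooth term of order zero},$$

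where $\sigma$ is smooth, symmetric and positive, with $\mathbf n$ as an eigenvector. On the end, let $\sigma-1=O(r^{-1})$ and let the last term be $O(r^{-2})$. Let $\mathcal C$ be a compact operator on the boundary space $H^{1/2}$, with values in the same subbundle as $\psi_\partial$. *If the map*

$$\mathcal H\ni\psi\mapsto(\mathcal L\psi,\ \psi_\partial-\mathcal C\psi)\in L^2\times H^{1/2}\tag{8}$$

*is injective, then it is onto.*

To see this, freeze the coefficients at a boundary point. The decaying solutions with tangential frequency $Y$ form an eigenspace of $i\gamma(\mathbf n)\gamma(\sigma Y)$. This matrix anticommutes with $\gamma(\mathbf n)$, so prescribing $\psi_\partial$ is an elliptic boundary condition. On the end, use Hardy's inequality and the flat identity $\|\partial\psi\|_2=\|\gamma^i\partial_i\psi\|_2$. Together these bound $\|\psi\|_{\mathcal H}$ by the norm of (8) and a compact term.

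The same holds along the straight path from $(\mathcal L,\mathcal C)$ to $(\gamma^i\nabla_i,0)$. All these maps are therefore semi-Fredholm with the same index, and it suffices to show that the last has no cokernel. A cokernel element is an $L^2$ spinor $\zeta$ with $\gamma^i\nabla_i\zeta=0$ and $\gamma(\mathbf n)\zeta=\zeta$. It is smooth up to the boundary by elliptic regularity [14]. Its current $\langle\zeta,\gamma^i\zeta\rangle$ is integrable and divergence-free, so $\oint|\zeta|^2=0$. Unique continuation gives $\zeta=0$.

Now (A) follows by the method of [11,15]. Consider $\gamma^i\hat\nabla_i\psi=0$, with $\varphi$ prescribed on $\Sigma$ and $\chi=0$ on the inner components. On those components (4) is non-negative. Hence (2) and the maximization over $\chi$ give

$$\int_M|\hat\nabla\psi|^2\le\mathcal B\le\oint_\Sigma\big(2\theta_-^{-1}|\mathcal D\varphi|^2-\tfrac12\theta_+|\varphi|^2\big).$$

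If $\varphi=0$, then $\mathcal B=-\frac12\oint\theta_-|\chi|^2$, so $\psi$ is parallel and vanishes on $\Sigma$. Thus (8) is injective, every $\varphi$ occurs, and $\lambda\ge1$. If $\lambda=1$, a minimizer in (5) yields a parallel spinor. Conversely, a parallel spinor satisfies $\mathcal D\varphi=\frac12\theta_-\chi$ and $\mathcal D\chi=\frac12\theta_+\varphi$, so its quotient in (5) is $1$.

To get beyond positivity we add two copies of the Hamiltonian. From now on $K=0$. Let $0\le f<1$ be a smooth function, and let $\nu$ be the unit normal of a foliation of a neighbourhood of its support. Put

$$\alpha=\frac1{1-f^2},\qquad\beta=\frac{f^2}{1-f^2},\qquad\mu=\alpha+\beta,$$

so that $\alpha-\beta=1$. The second spinor is a reflected and rescaled copy of the first:

$$\psi_1=\sqrt\alpha\,\psi,\qquad\psi_2=\sqrt\beta\,\varepsilon\psi,\qquad\mathcal U=U(\psi_1)+U(\psi_2).$$

The reflection reverses $\mathcal D$ and preserves $H$. So on each leaf (3) gives

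$$\mathcal U\cdot\nu=\mathrm{Re}\langle\psi,(\mathcal D-\tfrac12\mu H)\psi\rangle.\tag{9}$$

The pair thus sees a mean curvature enlarged by the factor $\mu$.

Let $a=\nabla_\nu\nu$, and let $b$ be the tangential gradient of $\log f$. Define

$$\xi_i=\alpha^{-1/2}\nabla_i\psi_1,\qquad\eta_i=\beta^{-1/2}\varepsilon\nabla_i\psi_2=\xi_i+\big(\partial_i\log f-c(\nabla_i\nu)\big)\psi .$$

Their tangential traces are $P=c^A\xi_A$ and $Q=c^A\eta_A$. Their trace-free parts are $\xi^\circ_A=\xi_A+c_AP/n$ and $\eta^\circ_A=\eta_A+c_AQ/n$. We shall also need

$$y=Q-P=(H+c(b))\psi,\qquad z=\xi_\nu-\eta_\nu=(c(a)-\partial_\nu\log f)\psi,\tag{10}$$

$$Z=\alpha P-\beta Q,\qquad L\psi=\xi_\nu+\beta z-2k\alpha\beta\,y-\mu Z.\tag{11}$$

The *two-spinor identity* is

$$\operatorname{div}\mathcal U=\tfrac14\mu R|\psi|^2+\mu^{-1}|\alpha\xi^\circ+\beta\eta^\circ|^2+(2-k)\mu|Z|^2+\alpha\beta V|\psi|^2+2\,\mathrm{Re}\langle L\psi,Z\rangle,\tag{12}$$

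where, with $\Pi^\circ$ the trace-free part of $\Pi$,

$$V=\mu^{-1}|\Pi^\circ|^2-H\,(2\partial_\nu\log f+k\mu H)+2\,a\cdot b-k(\mu-\mu^{-1})|b|^2.\tag{13}$$

The intrinsic curvature of the leaves does not appear. This is why their dimension and topology are unrestricted.

For the proof, note that $\varepsilon\gamma^i\xi_i=\xi_\nu-P$ and $\gamma^i\varepsilon\eta_i=\eta_\nu+Q$. Also $\sum_A|\xi_A|^2=|\xi^\circ|^2+|P|^2/n$, and likewise for $\eta$. Applying (2) to both spinors gives

$$\operatorname{div}\mathcal U-\tfrac14\mu R|\psi|^2=\big(\alpha|\xi^\circ|^2+\beta|\eta^\circ|^2\big)-k\big(\alpha|P|^2+\beta|Q|^2\big)+2\,\mathrm{Re}\big(\alpha\langle\xi_\nu,P\rangle-\beta\langle\eta_\nu,Q\rangle\big).$$

Since $P=Z+\beta y$ and $Q=Z+\alpha y$, the three brackets equal, in order,

$$\mu^{-1}|\alpha\xi^\circ+\beta\eta^\circ|^2+\alpha\beta\mu^{-1}|\eta^\circ-\xi^\circ|^2,$$

$$\mu|Z|^2+4\alpha\beta\,\mathrm{Re}\langle y,Z\rangle+\alpha\beta\mu|y|^2,$$

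$$\langle\xi_\nu+\beta z,Z\rangle+\alpha\beta\langle z,y\rangle.$$

The terms containing $Z$ add up to $2\,\mathrm{Re}\langle L\psi,Z\rangle+(2-k)\mu|Z|^2$. Because $c$ is skew-Hermitian,

$$|y|^2=(H^2+|b|^2)|\psi|^2,\qquad\mathrm{Re}\langle z,y\rangle=(a\cdot b-H\partial_\nu\log f)|\psi|^2,$$

$$|\eta^\circ-\xi^\circ|^2=(|\Pi|^2+|b|^2)|\psi|^2-|y|^2/n=(|\Pi^\circ|^2+k|b|^2)|\psi|^2 .$$

Substitution gives (12) and (13).

In (11) and (12) each factor $d\log f$ comes with a factor $f^2$, so all terms extend smoothly to the zeros of $f$. Where $f$ vanishes identically, $\varepsilon L=\gamma^i\nabla_i$ and (12) is just (2), whatever $\nu$ is used. Thus $\mathcal L=\varepsilon L$ is defined on all of $M$. Its principal part is $\varepsilon\nabla_\nu+\mu\gamma^A\nabla_A$, which has the form required in (8) when the boundary components are leaves.

If $L\psi$, $Z$ and $\alpha\xi^\circ+\beta\eta^\circ$ all vanish, then

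$$P=\beta y,\qquad\mu\xi^\circ=-\beta(\eta^\circ-\xi^\circ),\qquad\xi_\nu=2k\alpha\beta y-\beta z .$$

These equations determine every derivative of $\psi$. For $f$ bounded away from $1$ they give

$$|\nabla\psi|\le C\big(f|df|+f^2|\nabla\nu|\big)|\psi|.\tag{14}$$

It remains to make $V$ non-negative. Let $X=|X|\nu$ be a *divergence-free* field with $|X|\le x_0<1$. Then $\partial_\nu\log|X|=-H$. If $f$ is a function of $|X|$ and $\tau=d\log f/d\log|X|$, the second term of (13) is $(2\tau-k\mu)H^2$. It vanishes for the function $f=f_0(|X|)$ defined by

$$\mu^{-2}=1-|X|^k.\tag{15}$$

Indeed $f^2=(\mu-1)/(\mu+1)$, so (15) gives $d\log f=d\mu/(\mu^2-1)=\frac12k\mu\,d\log|X|$.

We also need an inner boundary condition. Suppose that $\mu_0=(1-x_0^k)^{-1/2}\le\lambda$. On a component with $H>0$ put $h=\frac12\mu_0H$. The matrix $\gamma_0$ commutes with $\mathcal D$ and exchanges the two halves of $\psi$. So (5) shows that $\mathcal D$ is invertible and that $\oint h^{-1}|\mathcal D\chi|^2\ge\oint h|\chi|^2$. We impose

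$$\chi=\mathcal D^{-1}(h\varphi)\quad\text{where }H>0,\qquad\chi=0\quad\text{on minimal components}.\tag{16}$$

This has the form required in (8), since $\mathcal D^{-1}$ is compact. The flux (9) vanishes on the minimal components. On the others, provided $\mu\le\mu_0$,

$$\oint\mathcal U\cdot\nu\ \ge\ \oint\big(h|\varphi|^2-h|\chi|^2\big)=\oint\big(h^{-1}|\mathcal D\chi|^2-h|\chi|^2\big)\ \ge\ 0.\tag{17}$$

To prove (B), work on each component of the band $\Sigma\times[0,T]$, with the metric pulled back by the flow. There $|\nabla t|=H$, so $X=x_0e^{-t}\nu$ is divergence-free. Take $x_0^k=1-\lambda(\Sigma_0)^{-2}$ and $f=f_0$. Then $b=0$ and $\alpha\beta V=\alpha\beta|\Pi^\circ|^2/\mu\ge0$.

Consider $\mathcal L\psi=0$, with (16) on $\Sigma_0$ and $\varphi$ prescribed on $\Sigma_T$. By (12) and (17),

$$0\le\int\operatorname{div}\mathcal U\le\oint_{\Sigma_T}\big(2\,\mathrm{Re}\langle\chi,\mathcal D\varphi\rangle-\tfrac12\mu H|\psi|^2\big).$$

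For $\varphi=0$ this forces $\psi=0$ on $\Sigma_T$, and every term of (12) vanishes. Then (14) gives $\psi\equiv0$. So the problem is solvable for every $\varphi$, and maximizing over $\chi$ shows that $\lambda(\Sigma_T)\ge\mu(T)$. By (15) this says

$$1-\lambda(\Sigma_T)^{-2}\ \ge\ e^{-kT}\big(1-\lambda(\Sigma_0)^{-2}\big).$$

Since $|\Sigma_T|=e^T|\Sigma_0|$, we have $m(\Sigma_T)\ge m(\Sigma_0)$. The argument can be restarted at any time, which proves (B).

A smooth flow need not reach infinity, so for (C) we obtain $X$ from an elliptic equation. For $1<p<2$ let $u$ solve

$$\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0,\qquad u|_\Sigma=1,\qquad u\to0\ \text{at infinity}.$$

We use three known facts.

(i) The solution exists and is $C^1$ up to $\Sigma$. It is smooth where $\nabla u\ne0$, which includes $\Sigma$. It is asymptotic, with two derivatives, to a positive multiple of $r^{-(n+1-p)/(p-1)}$ [16].

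(ii) The capacity $\oint_\Sigma|\nabla u|^{p-1}$ tends to $|\Sigma|_*$ as $p\to1$ [17,16].

(iii) Let $v$ be positive and $p$-harmonic on a ball of radius $\rho\le1$. At the centre, $(p-1)|\nabla v|\le Cv/\rho$, where $C$ depends only on the dimension and a lower sectional curvature bound [18, Theorem 1.1].

Let $d$ be the distance from $\Sigma$, smooth for $d\le d_0\le1$. Choose $C_1\ge1$ with $\Delta d\le C_1$ on this collar, and put $\kappa=C_1/(p-1)$. The function $(1-e^{-\kappa d})/(1-e^{-\kappa d_0})$ is $p$-superharmonic on the collar, so it dominates $1-u$ there. Hence $1-u\le Cd/(p-1)$. Applying (iii) to $1-u$ with $\rho=\frac12\min(d,d_0)$ gives

$$|\nabla u|\le C(p-1)^{-2}$$

on all of $M$, with $C$ independent of $p$.

Fix $x_0\in[0,1)$ with $x_0^k\le1-\lambda^{-2}$, and put

$$X=-x_0\,\frac{|\nabla u|^{p-2}\nabla u}{\sup|\nabla u|^{p-1}} .$$

This field is divergence-free, normal to $\Sigma$, and bounded by $x_0$. Since $(C(p-1)^{-2})^{p-1}\to1$, fact (ii) shows that its flux $\Phi$ satisfies

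$$\liminf_{p\to1}\Phi\ \ge\ x_0|\Sigma|_*.\tag{18}$$

If $x_0=0$ we take $f=0$. Otherwise $f$ must be cut off near the zeros of $X$. By (i), these lie in some region $r<r_1$. Fix a smooth non-decreasing $\Xi$ which is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. Choose $0<\delta<\min_{r=r_1}|X|$. Put $f=f_0\,\Xi(|X|/\delta)$ for $r\le r_1$, and $f=f_0$ outside.

Then $f$ is smooth and $\mu\le\mu_0$. The cutoff raises $\tau$ and lowers $\mu$, so $2\tau\ge k\mu$ wherever $f>0$. Since $a$ is the tangential gradient of $\log|\nabla u|$, we have $b=(p-1)\tau a$. Thus (13) becomes

$$V=\mu^{-1}|\Pi^\circ|^2+(2\tau-k\mu)H^2+(p-1)\tau\big[2-(p-1)k(\mu-\mu^{-1})\tau\big]|a|^2.$$

Here $(\mu-\mu^{-1})\tau=4f^2\tau/(1-f^4)$, and $f^2\tau\le\frac12k\mu_0+\sup\Xi'$. So $(\mu-\mu^{-1})\tau$ is bounded independently of $p$ and $\delta$. Hence $V\ge0$ for all $p$ close to $1$.

Next we find the flux at infinity. Let $\psi_\infty$ be supported in the end and constant for large $r$ in an asymptotically Cartesian frame. The flux of $\alpha U(\psi_\infty)$ tends to $\frac12n\omega E|\psi_\infty|^2$, as in Witten's proof [2,19]. By (i) and (15),

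$$\beta=\big(\tfrac14(\Phi/\omega)^k+o(1)\big)r^{1-n},\qquad\nu=\partial_r+o(1),\qquad rH\to n,$$

and $\nabla\nu$ and $d\log f$ are $O(r^{-1})$. Equation (3) gives $U(\varepsilon\psi)\cdot\nu=-U(\psi)\cdot\nu-H|\psi|^2$. The second spinor therefore contributes $-\frac14n\omega(\Phi/\omega)^k|\psi_\infty|^2$. Whenever $\psi-\psi_\infty$ has bounded support, we obtain

$$\frac{n\omega}2\Big[E-\frac12\Big(\frac\Phi\omega\Big)^k\Big]|\psi_\infty|^2=\oint_\Sigma\mathcal U\cdot\nu+\int_M\operatorname{div}\mathcal U,\tag{19}$$

where $|\psi_\infty|$ is the limiting length and the integrand is the right side of (12).

This formula extends to $\psi_\infty+\mathcal H$. For $\psi=\psi_\infty$, the fields $L\psi$, $Z$ and $\alpha\xi^\circ+\beta\eta^\circ$ are $O(r^{-q-1})+O(r^{-n})$, so they lie in $L^2$. Since the flux has a finite limit, the non-negative function $\alpha\beta V$ is integrable. Both it and $R$ are also $O(r^{-2})$. Every term of (19) is therefore continuous on $\psi_\infty+\mathcal H$, and the extension follows by density.

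Suppose now that $\psi\in\mathcal H$ satisfies $\mathcal L\psi=0$ and (16). The left side of (19) is zero and every term on the right is non-negative. So (14) holds, with a coefficient that is $O(r^{-n})$ and hence integrable along rays. If $\psi$ were non-zero, its length would be bounded below at infinity. This is impossible in $\mathcal H$, so (8) is injective.

We may therefore solve $\mathcal L\psi=0$ and (16) with $\psi\in\psi_\infty+\mathcal H$ and $|\psi_\infty|=1$. For this solution (19) reads

$$E=\frac12\Big(\frac\Phi\omega\Big)^k+\frac2{n\omega}\Big\{\oint_\Sigma\mathcal U\cdot\nu+\int_M\Big[\big(\tfrac14\mu R+\alpha\beta V\big)|\psi|^2+\frac{|\alpha\xi^\circ+\beta\eta^\circ|^2}{\mu}+(2-k)\mu|Z|^2\Big]\Big\}.\tag{20}$$

The boundary integral and each term of the density are non-negative. Use (18), and then let $x_0^k$ tend to $1-\lambda^{-2}$. This proves (C). Where the density of [1] localizes the whole energy, (20) localizes its excess over an amount arbitrarily close to the bound (7).

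We can now compare (7) with the earlier bounds. For a minimal boundary, with any number of components, it is the Riemannian Penrose inequality. That case is known without the spin assumption [7], but here it follows from a spinor identity and needs no flow.

For connected $\Sigma$ with $H>0$, conformal covariance identifies $\lambda$ with the lowest non-negative Dirac eigenvalue of the metric $\frac14H^2g|_\Sigma$. The inequalities of Hijazi and Bär [20] then give $k\lambda^2\|H\|_{L^n}^2\ge\mathcal Y$. Here $\mathcal Y$ is the Yamabe constant of $\Sigma$, equal to $8\pi$ for a two-sphere. Whenever $k\|H\|^2_{L^n}\le\mathcal Y$, we obtain an explicit sharp bound in every dimension:

$$E\ \ge\ \frac12\Big(\frac{|\Sigma|_*}\omega\Big)^k\Big[1-\frac k{\mathcal Y}\Big(\oint_\Sigma H^n\Big)^{2/n}\Big].\tag{21}$$

For an outer-minimizing two-sphere the right side is the Hawking mass. By the equality case of Bär's theorem, (7) is strictly stronger unless $H^2g|_\Sigma$ has constant curvature.

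The gain can change the sign of the bound. Take a non-round strictly convex surface in $\mathbb R^3$, and divide its mean curvature by a constant $\lambda_0>1$. These data bound a scalar-flat exterior foliated by mean-convex surfaces [21]. By (A) and (5) they have $\lambda=\lambda_0$, so (7) is positive. Their Hawking mass is negative when $\lambda_0$ is near $1$.

For an eigenspinor $\mathcal D\psi=\frac12\lambda H\psi$, the Lichnerowicz formula and the inequality $|\nabla^\Sigma\psi|^2\ge|\mathcal D\psi|^2/n$ give

$$2\Delta_\Sigma|\psi|^2\ \ge\ (R_\Sigma-k\lambda^2H^2)|\psi|^2.\tag{22}$$

Integrating against a positive function $v$ shows that

$$\lambda^{-2}\le k\max\frac{H^2}{R_\Sigma-2v^{-1}\Delta_\Sigma v}$$

whenever the denominator is positive. The choices $v=1$ and $v=1/H$ show that, in this setting, (7) implies both bounds of [10].

Equation (22) also gives the large-sphere limit in (C) when $E>0$. On the coordinate sphere $S_r$, the rescaled eigenvalue problem is an $O(r^{-q})$ perturbation of the round one, whose lowest eigenspinors have constant length. So we may take $|\psi|^2=1+O(r^{-q})$ in the mean. Let $G$ be the Einstein tensor of $g$. The Gauss equation and the curvature formula for the energy [22] are

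$$R_\Sigma=kH^2-|\Pi^\circ|^2-2G(\nu,\nu),\qquad r\oint_{S_r}G(\nu,\nu)\to-n(n-1)\omega E .$$

Integrate (22) and insert these. The errors are $O(r^{n-2q-2})=o(r^{-1})$, so $\lambda^2-1\ge(2E+o(1))r^{1-n}$. Thus $\liminf m(S_r)\ge E$. Large coordinate spheres form a mean-convex foliation and are therefore outer-minimizing, so (C) gives $m(S_r)\le E$. Hence $m(S_r)\to E$.

To sum up, a variational choice of the boundary spinor turns the quadratic spinor Hamiltonian into a covariant, non-negative quasi-local mass. A reflected second spinor, weighted by a divergence-free field, keeps the Hamiltonian density non-negative while subtracting a definite amount from the energy. This gives monotonicity in every dimension and topology, and it replaces the lower bound zero by the sharp bound (7).

Several questions remain. The definition and (A) are spacetime statements, but (B) and (C) concern only the Riemannian form of the mass, and (B) concerns only smooth flows. We have not classified the cases of equality in (7). Vanishing mass characterizes a parallel spinor, which in spacetime allows plane-fronted waves as well as flat space. It would be natural to seek versions of (12) with extrinsic curvature, electric charge or a cosmological constant.
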